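\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\PP{\mathbb P}\def\EE{\mathbf E}
\def\A{\mathbf a}\def\ep{\varepsilon}\def\<{\langle}\def\>{\rangle}
\def\F{\mathcal F}
\DeclareMathOperator{\Div}{div}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}

\title{\bf Darcy's Law for Interacting Brownian Particles of Non-Gradient Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove the hydrodynamic limit, in every dimension, for Brownian particles with a
repulsive pair potential $V$ and a mobility that depends on the nearby particles and
on a quenched ergodic medium. The limit is a generalized porous medium equation. The
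result covers all bounded profiles if $1-e^{-V}$ is positive definite, and all
profiles below an explicit density otherwise.
\end{abstract}
\noindent AMS subject classification: 60K35, 82C22, 76S05.\\
\noindent Keywords: hydrodynamic limit, non-gradient system, Gibbs point process.

\section{Introduction and Main Results}

We begin with the particle system. Let $d\ge1$, and let $\Gamma$ be the space of
locally finite configurations (integer-valued measures) $\eta$ on $\R^d$, with the
vague topology. We write $\eta\pm x$ for $\eta\pm\delta_x$, $\eta_\Lambda$ for the
restriction to $\Lambda$, and $B_r$ for the closed ball of radius $r$. The pair
potential is $V(x)=v(|x|^2)$, where either $v=0$ or
\begin{equation}\label{V}
v\in C^3([0,\infty)),\qquad v'\le0,\qquad v'(0)<0,\qquad v=0\ \text{ on }[1,\infty).
\end{equation}
Put $H(\eta)=\sum_{\{x,y\}\subset\eta}V(x-y)$ and $W(x,\eta)=\sum_{y\in\eta}V(x-y)$.

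The medium is a point $\omega$ of a compact metric space $\Omega$, which carries a
continuous action $(\tau_y)_{y\in\R^d}$ and an ergodic invariant probability $\PP$.
On $\Gamma$, $\tau_y$ is the translation taking $y$ to the origin. The mobility
matrix acts on families $(\xi_x)_{x\in\eta}$ of vectors by
\begin{equation}\label{a}
(\A\xi)_x=a_0(\tau_x(\omega,\eta))\,\xi_x+\sum_{y\in\eta-x}a_1(y-x,\tau_x(\omega,\eta))\,\xi_y .
\end{equation}
Here $a_0,a_1$ are bounded continuous $d\times d$ matrix functions that depend on the
configuration only through its restriction to $B_2$, and $a_1(y,\cdot)=0$ for
$|y|\ge1$. We assume that for some $\gamma\ge1$, all $\omega$ and all finite $\eta$,
\begin{equation}\label{ell}
\A\ \text{is symmetric and}\quad \gamma^{-1}\le\A\le\gamma .
\end{equation}

Place $n=n_N=O(N^d)$ particles on the torus $\T_N=[0,N)^d$, and let $\mu^N$ be the
probability on $\T_N^n$ with density proportional to $e^{-H}$. As the medium is not
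periodic, we fix any measurable, permutation covariant matrix $\A^N$ that satisfies
\eqref{ell} and is given by \eqref{a} for the particles in $[3,N-3]^d$. One choice is
$\chi\A\chi+1-\chi$, with $\chi$ the indicator of $[2,N-2]^d$. Let $(x_i(t))_{i\le n}$
be the diffusion with Dirichlet form
\[
N^2\int\nabla F\cdot\A^N\nabla F\,d\mu^N,\qquad F\in H^1(\T_N^n).
\]
We study its empirical measure $\pi^N_t=N^{-d}\sum_i\delta_{x_i(t)/N}$ on the unit
torus $\T^d$.

The limit equation involves two functions of the density. The first is the pressure.
Let $Z_\Lambda(z)=\sum_m\frac{z^m}{m!}\int_{\Lambda^m}e^{-H}$ and
$p(z)=\lim|\Lambda|^{-1}\log Z_\Lambda(z)$. Every $\rho>0$ is a subgradient of
$\lambda\mapsto p(e^\lambda)$ at exactly one $\lambda$ (see \S2). We set
$P(\rho)=p(e^\lambda)$ and $P(0)=0$. Define also
\[
C_V=\int(1-e^{-V}),\qquad \kappa=\sup_{k\in\R^d}\int(e^{-V(x)}-1)\cos(k\cdot x)\,dx\in[0,C_V],
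\]
\begin{equation}\label{rho*}
\alpha(\rho)=\max\big\{1-C_V\rho,\ e^{-\rho\int V}\big\},\qquad
\rho_*=\sup\{\rho:\ \kappa\rho<\alpha(\rho)\}.
\end{equation}
For $0<\rho<\rho_*$ there is a unique stationary Gibbs measure $\mu_\rho$ of density
$\rho$.

The second function is the permeability. A \emph{stationary field} is a measurable
family $\xi_x(\omega,\eta)=\xi_0(\tau_x(\omega,\eta))$, $x\in\eta$. Its mean under a
stationary law is $\<\xi\>=E\sum_{x\in\eta\cap[0,1]^d}\xi_x$. Let $\mathcal H_\rho$
be the Hilbert space of $\R^d$-valued stationary fields with $\<|\xi|^2\><\infty$
under $\PP\otimes\mu_\rho$. A function $F(\omega,\eta)$ is \emph{local} if it depends
on $\eta$ only in a bounded set. Let $\mathcal C$ consist of the bounded continuous
local $F$ that have a bounded continuous gradient $\nabla_xF$ in the position of each
point $x\in\eta$. Put $(DF)_x=\int_{\R^d}\nabla_x(F\circ\tau_y)\,dy$, and let
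$\mathcal E_\rho$ be the closure of $D\mathcal C$ in $\mathcal H_\rho$. The symmetric
matrix $K(\rho)$ is given by the variational Green--Kubo formula
\begin{equation}\label{K}
e\cdot K(\rho)e=\frac1\rho\inf_{F\in\mathcal C}\big\<(e+DF)\cdot\A(e+DF)\big\>,\qquad e\in\R^d,
\end{equation}
and $K(0)=I$. The limit equation is
\begin{equation}\label{pde}
\partial_t\bar\rho=\Div\big(K(\bar\rho)\nabla P(\bar\rho)\big),\qquad \bar\rho_0=\rho_0 .
\end{equation}
Fix $T>0$. By a solution we mean a distributional solution in
$L^2(0,T;H^1)\cap C([0,T];L^2)$ with values in a compact subset of $[0,\rho_*)$.

\begin{thm}\label{T1}
Let $\omega$ satisfy $N^{-d}\int_{[0,N]^d}\delta_{\tau_y\omega}\,dy\to\PP$, as
$\PP$-almost every $\omega$ does. Suppose that the initial laws $f_0\mu^N$ satisfy
$\int f_0\log f_0\,d\mu^N=O(N^d)$, and that $\pi^N_0\to\rho_0\,du$ in probability,
where $\|\rho_0\|_\infty<\rho_*$. Then \eqref{pde} has a unique solution, and for
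every $\phi\in C(\T^d)$,
\[
\sup_{t\le T}\Big|\int\phi\,d\pi^N_t-\int\phi\,\bar\rho_t\,du\Big|\longrightarrow0\quad\text{in probability.}
\]
\end{thm}

\paragraph{Remark 1.1.} We always have $\rho_*\ge1/(2C_V)$. If $1-e^{-V}$ is positive
definite, then $\rho_*=\infty$. Examples are $V=0$ and $1-e^{-V}=c\,g*g$, where
$g\ge0$ is smooth, radially nonincreasing and supported in $B_{1/2}$, and
$0<c\|g\|_2^2<1$. The repulsion $V(0)$ can thus be arbitrarily large.

\medskip
The identification of $K$ rests on a result of independent interest. Call
$\xi\in\mathcal H_\rho$ \emph{closed} if, for every $m\ge1$ and almost every
$(\omega,\eta)$, the vector field
\[
(x_1,\dots,x_m)\longmapsto\big(\xi_{x_k}(\omega,\eta+x_1+\dots+x_m)\big)_{k\le m}
\]
is curl free on $\R^{md}$ in the sense of distributions.

\begin{thm}\label{T2}
If $0<\rho<\rho_*$, every closed field in $\mathcal H_\rho$ is the sum of a constant
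vector and an element of $\mathcal E_\rho$.
\end{thm}

We now describe earlier work; see \cite{Sp} for the physical background. The case
$\A=I$ is of gradient type. Varadhan \cite{V91} settled it for $d=1$ by the entropy
method of \cite{GPV}. For $d\ge2$ the entropy bound does not by itself make the
microscopic stress uniformly integrable, and Uchiyama's theorem \cite{U} assumes an
unproved moment bound on the evolving density; see also the review \cite{FLR}.
Non-gradient systems have been treated on the lattice, by Varadhan \cite{V93}, Quastel
\cite{Q92}, and Funaki, Uchiyama and Yau \cite{FUY} for product measures, by Varadhan
and Yau \cite{VY} for mixing Gibbs measures, and in \cite{FM,Q06} for site disorder.
Theorem \ref{T2} is the continuum counterpart of the decomposition of closed forms used
there. In the continuum, Giunti, Gu and Mourrat \cite{GGM} studied the case $V=0$,
$a_1=0$, with measurable $a_0$ and no medium. For that model, finite-volume
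approximation \cite{GGM}, smoothness of the diffusion matrix \cite{GGMN} and
equilibrium correlations \cite{GMN} are understood, and the hydrodynamic limit is left
in \cite{GGM} to future work. We know of no earlier hydrodynamic limit for non-gradient
Brownian particles with a pair potential in $d\ge2$.

Three comments on Theorem \ref{T1} are in order. 1) It assumes no moment bound, no
mixing of the medium and no regularity of $K$. 2) It assumes nothing about the Gibbs
states above $\rho_*$, although the initial law may contain dense clusters. 3) It does
not cover profiles exceeding $\rho_*$, hard cores, long-range mobilities or an
external potential.

Section 2 collects the equilibrium theory. In \S3 we bound the stress in $L^q$ for
some $q>1$. The reason for this bound is that a dense cluster whose stress degenerates
in some direction is unstable in that direction, so the stress is uniformly elliptic
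as well as nearly divergence free. Theorem \ref{T1} is proved in \S4. There we obtain
Darcy's law on the set $\{\rho<\rho_*\}$ from a local limit of the field
$N\nabla\log f_t$, and then show that the density never leaves this set. Theorem
\ref{T2} is proved in \S5, using only \S2.

\section{The equilibrium states}

Let $\Lambda$ be bounded and let $b:\Lambda\to(0,1]$ be measurable. Denote by
$\nu^b_m$ the probability on $\Lambda^m$ with density proportional to
$e^{-H}\prod_ib(x_i)$, and by $\hat\nu^b_z$ the corresponding grand canonical measure
with activity $z$. Let $\Var_i$ be the conditional variance given $(x_j)_{j\ne i}$.

Fourier conditions for the gap in (b) below go back to \cite{KKO}; see \cite{Go} for
their use in proving uniqueness. The reduction to two particles follows the
local-to-global arguments of \cite{Ca,Op}.

\begin{lem}\label{gap}
{\rm(a)} Suppose that $\int_\Lambda b\,e^{-W(\cdot,\eta)}\ge Z>0$ for every $\eta$
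with $m-1$ points. Then for symmetric $F\in L^2(\nu^b_m)$,
\[
(1-m\kappa/Z)\Var F\le\sum_iE\Var_iF .
\]
{\rm(b)} Under $\hat\nu^b_z$ we have
$(1-z\kappa)\Var F\le E\sum_{x\in\eta}|F(\eta)-F(\eta-x)|^2$.
\end{lem}

\begin{proof}
(a) We may assume $m\ge2$ and $\ep:=\kappa/Z<1$. Condition on $x_3,\dots,x_m$ and
absorb their potential into $b$. If $\int gb=0$, Plancherel's theorem gives
\[
\iint g(x)g(y)b(x)b(y)e^{-V(x-y)}\le\kappa\int g^2b\le\ep\iint g(x)^2b(x)b(y)e^{-V(x-y)} .
\]
Thus $E[g(x_1)g(x_2)]\le\ep Eg(x_1)^2$ on a hyperplane. The same bound holds for all
centred $g$. Otherwise it would fail at every nonzero element of the plane spanned by
$1$ and $g$, and this plane meets the hyperplane.

Let $F(x_1,x_2)$ be centred and symmetric, and put $g(x_1)=E[F|x_1]$. Then
\[
2Eg^2=E[F(g(x_1)+g(x_2))]\le\|F\|_2\big(2(1+\ep)Eg^2\big)^{1/2},
\]
so $2Eg^2\le(1+\ep)\|F\|_2^2$. Consider the projections
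$A_iF=F-E[F|x_j,j\ne i]$. We have shown that $A_1+A_2\ge1-\ep$ on centred symmetric
functions of $(x_1,x_2)$. Hence $(A_1+A_2)^2\ge(1-\ep)(A_1+A_2)$ on symmetric
functions. For $A=\sum_iA_i$ it follows that, on symmetric functions of $m$ variables,
\[
A^2=\sum_{i<j}(A_i+A_j)^2-(m-2)A\ge(1-(m-1)\ep)A .
\]
The kernel of $A$ consists of the constants, which proves (a).

(b) Adjoin to $\Lambda$ a point $*$ of mass $R$ at which particles do not interact.
The proof of (a) applies with $Z=R$ and $m=\lfloor zR\rfloor$. Bound $\Var_iF$ by
comparison with the value of $F$ at $x_i=*$. As $R\to\infty$, the density with respect
to $\hat\nu^b_z$ of the configuration in $\Lambda$ tends boundedly to $1$, and (b)
follows.
\end{proof}

A \emph{Gibbs state} of activity $z$ is a stationary law on $\Omega\times\Gamma$, with
first marginal $\PP$, such that for all $\phi\ge0$,
\begin{equation}\label{GNZ}
E\sum_{x\in\eta}\phi(x,\omega,\eta-x)=zE\int\phi(x,\omega,\eta)e^{-W(x,\eta)}dx .
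\end{equation}
We use the following standard facts \cite{De,GK,Ru}. Gibbs states exist for every
$z>0$ and are dominated by the Poisson process of intensity $z$. Given $\omega$ and
$\zeta=\eta_{\Lambda^c}$, the law of $\eta_\Lambda$ is $\hat\nu^b_z$ with
$b=e^{-W(\cdot,\zeta)}$. The limit $p(z)$ is the same along the dilates of any
parallelepiped. Finally, under $\hat\nu^1_z$ one has Ginibre's inequality
$\Var\eta(\Lambda)\ge E\eta(\Lambda)/(1+zC_V)$.

The \emph{stress} of a configuration is the nonnegative matrix-valued measure
\[
S=\sum_{x\in\eta}I\delta_x+\sum_{\{x,y\}\subset\eta}2|v'(|x-y|^2)|\,(x-y)\otimes(x-y)\int_0^1\delta_{y+s(x-y)}\,ds .
\]
Part (i) of the next result is the virial theorem; compare \cite{U}.

\begin{prp}\label{eq}
The function $P$ is well defined and nondecreasing, and:
\begin{enumerate}
\item[\rm(i)] Every Gibbs state of density $\rho$ satisfies $ES([0,1]^d)=P(\rho)I$.
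\item[\rm(ii)] $P$ is bi-Lipschitz on $[0,k]$ for every $k<\rho_*$.
\item[\rm(iii)] For $0<\rho<\rho_*$ there is exactly one Gibbs state of density
$\rho$. It is ergodic and of the form $\PP\otimes\mu_\rho$ with $\mu_\rho$ tail
trivial, and its activity satisfies $z\kappa<1$.
\end{enumerate}
\end{prp}

\begin{proof}
Take a Gibbs state of activity $z$ and density $\rho$. Let $\Lambda$ be a cube of side
$\ell$, and let $\Lambda^-$ be the set of its points at distance more than $1$ from
$\Lambda^c$. The law of $\eta_\Lambda$ has density at most
$Z_\Lambda/Z_{\Lambda^-}\le e^{z|\Lambda\setminus\Lambda^-|}$ with respect to
$\hat\nu^1_z$. For $z'>0$ and a matrix $A$ near $I$, Jensen's inequality and a change
of variables therefore give
\[
E\Big[H(\eta_\Lambda)-H(A\eta_\Lambda)+\eta(\Lambda)\log\frac{z'\det A}z\Big]
\le\log\frac{Z_{A\Lambda}(z')}{Z_\Lambda(z)}+o(\ell^d).
\]
Letting $\ell\to\infty$, we get
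\[
\frac12\Big\<\sum_{y\in\eta-x}\big[V(y-x)-V(A(y-x))\big]\Big\>+\rho\log\frac{z'\det A}z\le p(z')\det A-p(z).
\]
The choice $A=I$ shows that $\rho$ is a subgradient of $p(e^\lambda)$ at $\log z$. For
$z'=z$ there is equality at $A=I$, and differentiation there gives
$ES([0,1]^d)=p(z)I$. Moreover $\rho=zEe^{-W(0,\eta)}$. By Jensen's inequality and
$e^{-\sum V}\ge1-\sum(1-e^{-V})$,
\begin{equation}\label{zrho}
z\alpha(\rho)\le\rho\le z .
\end{equation}
Hence the subgradients fill $(0,\infty)$.

In finite volume, the logarithmic derivative of the density with respect to
$\lambda=\log z$ is $\Var\eta(\Lambda)/E\eta(\Lambda)$. It is at least
$(1+zC_V)^{-1}$, so $p(e^\lambda)$ is strictly convex. This proves the first assertion
and (i). If $z\kappa<1$, the same ratio is at most $(1-z\kappa)^{-1}$ by Lemma
\ref{gap}(b). In this range the density $\rho(z)$ is therefore single valued and
continuous, and $1-z\kappa\le dP/d\rho\le1+zC_V$. By \eqref{zrho} and \eqref{rho*},
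these densities cover $(0,\rho_*)$. This proves (ii) and reduces (iii) to a statement
about a fixed $z$ with $z\kappa<1$.

Let $g(\eta)$ be bounded and local, and put $g_y=g\circ\tau_y$. Let $\Lambda'$ be a
concentric cube of side $\ell-O(1)$ such that $g_y$ depends only on $\eta_\Lambda$ for
$y\in\Lambda'$. Fix a boundary condition $\zeta$ and signs $s(y)$. Put
$\bar g=\fint_{\Lambda'}s(y)g_y\,dy$ and $b_t=e^{-tW(\cdot,\zeta)}$ for $0\le t\le1$.
Lemma \ref{gap}(b) gives
\[
\Big|\frac d{dt}\hat\nu^{b_t}_z(\bar g)\Big|=\Big|\Cov\Big(\bar g,\sum_{x\in\eta}W(x,\zeta)\Big)\Big|
\le C\ell^{-d/2}\|W(\cdot,\zeta)\|_{L^2(\Lambda)} .
\]
Integrate in $t$, optimize over the signs and average over $\zeta$. With
$c_y=\hat\nu^1_z(g_y)$ we obtain
\[
\fint_{\Lambda'}E\big|E[g_y|\omega,\eta_{\Lambda^c}]-c_y\big|\,dy\le C\ell^{-1/2}.
\]
Let $\mathcal T=\bigcap_\Lambda\sigma(\omega,\eta_{\Lambda^c})$. Conditioning on
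$\mathcal T$ and using stationarity, we find $E[g|\mathcal T]=\lim\fint_{\Lambda'}c_y\,dy$.
This constant is the same for all Gibbs states of activity $z$. So the state is unique,
$\eta$ is independent of $\omega$, and $\mu_\rho$ is tail trivial. In particular
$\mu_\rho$ is mixing, and $\PP\otimes\mu_\rho$ is ergodic.
\end{proof}

Applying \eqref{ell} in large cubes shows that $\A$ acts on $\mathcal H_\rho$ as a
symmetric operator with the same bounds. By stationarity,
\begin{equation}\label{DF}
\<DF\cdot j\>=E\sum_{x\in\eta}\nabla_xF\cdot j_x,\qquad F\in\mathcal C,\quad j\in\mathcal H_\rho .
\end{equation}
This vanishes for constant $j$, since $\mu_\rho$ is translation invariant. Hence
$\gamma^{-1}\le K\le\gamma$. By uniqueness, $\rho\mapsto\mu_\rho$ is weakly continuous.
So $e\cdot K(\rho)e$ is upper semicontinuous on $(0,\rho_*)$, and $K$ is Borel.

\section{Stress estimates and an elliptic inequality}

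Let $f_t\mu^N$ be the law at time $t$. We may take $f_t$ symmetric. Since the
generator is uniformly elliptic, for $t>0$ the function $f_t$ lies in $H^1$ and is
bounded above and away from zero. Put
\[
\xi_i=N\nabla_i\log f_t,\qquad j=\A^N\xi,\qquad n_i=\#\{k:\ |x_k-x_i|\le2\}.
\]
Let $\EE$ denote the average over $t$ uniform in $[0,T]$ and
$(x_i)\sim f_t\mu^N$. Constants $c,C$ do not depend on $N$, which is large. We have
\begin{equation}\label{ent}
\EE\sum_i\big(|\xi_i|^2+|j_i|^2+\log n_i\big)\le CN^d,\qquad
\EE\sum_in_i\le CN^d\quad\text{if }V\ne0 .
\end{equation}
The bounds on $\xi$ and $j$ express the decay of entropy. For the others, Jensen's
inequality shows that the uniform average of $e^{-H}$ is at least $e^{-CN^d}$. Hence
the mean energy, and the entropy relative to the uniform law, are both $O(N^d)$. The
entropy inequality then bounds $\sum\log n_i$. If $V\ne0$, a partition into small
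cubes gives $\sum n_i\le C(H+n)$.

Let $w_r$ be the Poisson kernel, with Fourier multiplier $e^{-r|k|}$, periodized to
$\T_N$. For $1\le r\le N$, $|h|\le4$ and $k\le2$,
\begin{equation}\label{w}
w_r\le Cr^{-d},\qquad|\nabla^kw_r(x+h)|\le Cr^{-k}w_r(x).
\end{equation}
Put $S_r=w_r*S$, $\eta_r=w_r*\eta$ and $\iota_r=w_r*\sum_i|\xi_i|^2\delta_{x_i}$.
Norms $\|\cdot\|_s$ on $\T_N$ refer to normalized Lebesgue measure. For a vector field
$X$ on $\T_N$ we have
$\int\nabla X:dS=\sum_i(\Div X(x_i)-X(x_i)\cdot\nabla_iH)$. Integration by parts
therefore gives
\begin{equation}\label{ibp}
\EE\Big[\Phi\int\nabla X:dS\Big]=-\EE\sum_iX(x_i)\cdot\big(\nabla_i\Phi+N^{-1}\Phi\,\xi_i\big).
\end{equation}

\begin{lem}\label{div}
Let $s=4/3$ if $V\ne0$, and $s=1$ if $V=0$. For $1\le r\le N$,
\[
\big(\EE\|\Div S_r\|_s^s\big)^{1/s}\le C(r^{-1-d/2}+N^{-1}).
\]
\end{lem}

\begin{proof}
Fix $y$ and a coordinate vector $e$. Write $\partial=e\cdot\nabla$,
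$w_i=w_r(x_i-y)$ and $V_{ik}=V(x_i-x_k)$. For $X=e\,w_r(\cdot-y)$,
\[
Y:=-e\cdot\Div S_r(y)=\int\nabla X:dS=\sum_i\partial w_i-\sum_{i<k}(w_i-w_k)\partial V_{ik}.
\]
The derivative $\sum_iw_i\partial_iY$ equals
\[
\sum_iw_i\partial^2w_i-\sum_{i<k}\big[(w_i\partial w_i-w_k\partial w_k)\partial V_{ik}+(w_i-w_k)^2\partial^2V_{ik}\big].
\]
By \eqref{w}, its absolute value is at most $Cr^{-d-2}\sum_iw_in_i$, with $1$ in place
of $n_i$ if $V=0$. Let $h=r^{-1-d/2}$, and use \eqref{ibp} with
$\Phi=Y(Y^2+h^2)^{s/2-1}$. Then $|\Phi|\le|Y|^{s-1}$, $0\le d\Phi/dY\le h^{s-2}$ and
$|Y|^s\le C(Y\Phi+h^s)$. Averaging over $y$ gives
\[
\EE\|Y\|_s^s\le Ch^s+CN^{-1}\EE\fint|Y|^{s-1}(\eta_r\iota_r)^{1/2}.
\]
By \eqref{ent}, $\EE\|\iota_r\|_1\le C$. Also $\|\eta_r\|_1\le C$, and
$\EE\|\eta_r\|_2^2\le C$ if $V\ne0$. Thus $\EE\fint(\eta_r\iota_r)^{s/2}\le C$ in both
cases. Young's inequality completes the proof.
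\end{proof}

For the rest of this section $V\ne0$, $\sigma=1/(3d)$ and $q=1+\sigma$.

\begin{lem}\label{stab}
There is $c_1\in(0,1/d]$ such that the set
$\mathcal B=\{y:\ S_1(y)\not\ge c_1(\tr S_1(y))I\}$ satisfies
$\EE\|S_11_{\mathcal B}\|_q^q\le C$.
\end{lem}

\begin{proof}
Now let $w_i=w_1(x_i-y)$. Take a smooth $\chi$ with $1_{B_1}\le\chi\le1_{B_2}$. For
unit vectors $e$ put
\[
U=\sum_{i,k}w_i\chi(x_i-x_k),\qquad A_e=-\sum_{i\ne k}w_i\,\partial_e^2V(x_i-x_k).
\]
Tile the torus by cubes $\square$ of a small side, bounded below uniformly in $N$. By
\eqref{w}, both $U$ and $\sum_iw_in_i$ are comparable to
$\sum_\square w_\square\eta(\square)^2$, where $w_\square$ is the value of
$w_1(\cdot-y)$ at the centre. Hence
\[
\EE\|U\|_1\le C,\qquad\eta_1^2+\tr S_1+|A_e|\le CU,\qquad|A_e-A_{e'}|\le C|e-e'|U .
\]
Since $v'(0)<0$, the same comparison gives, for some $c_0>0$,
\[
\sum_{i\ne k}w_i|v'(|x_i-x_k|^2)|\ge c_0U-C\eta_1 .
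\]
The function $v''$ vanishes at each zero of $v'$, because such a zero is an interior
maximum of $v'$. By compactness, $v''\le C_\delta|v'|+\delta$ on $[0,1]$ for every
$\delta>0$. Therefore
\[
2|v'|=-\partial_e^2V+4v''\,(e\cdot x)^2\le-\partial_e^2V+4C_\delta|v'|(e\cdot x)^2+4\delta\chi .
\]
Sum over pairs with the weights $w_i$, take $\delta=c_0/4$, and use
$\eta_1\le e\cdot S_1e$. This yields
\begin{equation}\label{alt}
c_0U\le A_e+C\,e\cdot S_1e .
\end{equation}
If $A_e\le c_0U/4$ for all $e$ in a sufficiently fine finite net, then \eqref{alt}
gives $S_1\ge cUI\ge c_1(\tr S_1)I$. It remains to prove, for a fixed $e$, that
\begin{equation}\label{bad}
\EE\fint U^q\,1\{A_e>c_0U/4\}\le C .
\end{equation}

Write $\partial_i=e\cdot\nabla_i$. For $g\in H^1(\T_N^n)$, integration by parts gives
\[
-\int(\partial_i^2H)g^2\,d\mu^N=\int\big(2g\,\partial_ig\,\partial_iH-g^2(\partial_iH)^2\big)d\mu^N\le\int|\nabla_ig|^2d\mu^N .
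\]
Let $G=(A_e-c_0U/8)_+(1+U)^{\sigma/2-1}$. Then
\[
G^2\le C(1+U)^\sigma,\qquad|\nabla_iG|\le Cw_in_i(1+U)^{\sigma/2-1}.
\]
Take $g=G\sqrt{w_if_t}$ and sum over $i$. Since $\sum_iw_i^3n_i^2\le CU^2$, we get
\[
\EE[A_eG^2]\le C\,\EE\big[(1+U)^\sigma(1+\eta_1+N^{-2}\iota_1)\big].
\]
The average over $y$ of the right side is bounded. Indeed $\eta_1\le CU^{1/2}$, and
$U\le CN^{2d}$ implies $(1+U)^\sigma\le CN^2$. Finally $A_eG^2\ge0$ everywhere, and
$A_eG^2\ge cU^q$ where $U\ge1$ and $A_e>c_0U/4$. This proves \eqref{bad}.
\end{proof}

Positive matrix fields with controlled divergence gain integrability, as shown in
\cite{FS,Se}. As in \cite{GRS}, we obtain this gain by duality with a nonlinear
elliptic equation. We use the following consequence of the Evans--Krylov theorem, the
Alexandrov estimate and Caffarelli's $W^{2,p}$ estimate \cite[Chapters 3 and 6--9]{CC}.

\begin{thm}\label{caff}
Let $\mathcal A(M)=\min\{B:M\ |\ B=B^T\ge c_1I,\ \tr B=1\}$, $q'>d$ and $R>0$. For
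every smooth $g$ on $B_{2R}$ there is $\phi\in C^2(B_R)$ such that
$\mathcal A(\nabla^2\phi)=g$ on $B_R$ and
$\|\phi\|_{W^{2,q'}(B_R)}\le C\|g\|_{L^{q'}(B_{2R})}$.
\end{thm}

Let $\Pi_r=\Delta^{-1}\Div\Div S_r$, normalized to have mean zero.

\begin{prp}\label{high}
We have $\EE\|S_1\|_q\le C$, and for $1\le r\le R\le N$,
\begin{equation}\label{Pi}
\EE\|\Pi_r-\Pi_R\|_{4/3}\le C(r^{-d/2}+R/N).
\end{equation}
\end{prp}

\begin{proof}
We have $\partial_r\Pi_r=(-\Delta)^{-1/2}\Div(\Div S_r)$. So \eqref{Pi} follows from
Lemma \ref{div} and the boundedness of the Riesz transforms. Also
$\|\Pi_N\|_{4/3}\le C\|S_1\|_1$ by \eqref{w}. Hence $\EE\|\Pi_1\|_q\le C$.

Rescale $\T_N$ to the unit torus and extend periodically. Let $q'=3d+1$, the conjugate
of $q$. Take a smooth $g\ge0$ supported in the unit cube, with $\|g\|_{q'}\le1$, and
let $\phi$ be given by Theorem \ref{caff} with $R=2d$. Its $C^1$ norm is bounded, by
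Sobolev's inequality. Let $0\le\zeta\in C_c^\infty(B_R)$ equal $1$ on the cube. Off
$\mathcal B$ we have $g\tr S_1\le S_1:\nabla^2\phi$. Therefore
\[
\int g\tr S_1\le\int S_1:\nabla^2(\zeta\phi)+C\|S_1\|_1+C\|S_11_{\mathcal B}\|_q .
\]
The integral on the right equals $\int\Pi_1\Delta(\zeta\phi)\le C\|\Pi_1\|_q$. Take
the supremum over $g$, then the expectation, and apply Lemma \ref{stab}.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Let $\phi$ be smooth. When the process starts from $\mu^N$, the increments of
$\int\phi\,d\pi^N_t$ split into a forward and a backward martingale
\cite[Theorem 5.7.1]{FOT}, with brackets growing at rate $O(N^{-d})$. An oscillation
larger than $\delta$ within some time interval of length $h$ thus has probability at
most $Ch^{-1}\exp(-c\delta^2N^d/h)$. By the entropy inequality, its probability under
our initial law is at most $Ch/\delta^2+o(1)$. So $(\pi^N)$ is tight among continuous
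measure-valued paths. We pass to a subsequence converging in law to a process $(\pi_t)$.

It suffices to prove that $\pi_t=\rho_t\,du$ almost surely for almost every $t$, and
that there is a vector field $J_t(u)$, a measurable function of $(t,\pi_t,u)$, with
the following three properties. First, $E\iint|J|^2/\rho<\infty$ and
\begin{equation}\label{C1}
E\Phi(t,\pi_t)=\Phi(0,\pi_0)+E\int_0^t\Big(\partial_s\Phi+\int J_s\cdot\nabla\frac{\delta\Phi}{\delta\pi}\,du\Big)ds
\end{equation}
for $\Phi(t,\pi)=\int B(t,u,\varphi*\pi(u))\,du$, with $B\in C^1$ and $\varphi$ smooth.
Second,
\begin{equation}\label{C2}
P(\rho)\ge\rho,\qquad\sqrt{P(\rho_t)}\in H^1,\qquad E\iint\big|\nabla\sqrt{P(\rho)}\big|^2<\infty .
\end{equation}
Third,
\begin{equation}\label{C3}
J=-K(\rho)\nabla P(\rho)\quad\text{almost everywhere on }\{\rho<\rho_*\}.
\end{equation}
We deduce the theorem from these statements before proving them.

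\begin{lem}\label{max}
Almost surely, $\rho\le\|\rho_0\|_\infty$ almost everywhere.
\end{lem}

\begin{proof}
Choose $\|\rho_0\|_\infty=k_0<k<k_1<k_2<\rho_*$. Let $\beta$ be smooth and convex,
zero on $[0,k_0]$, positive beyond $k_0$, and affine on $[k,\infty)$. A superscript
$\ep$ denotes convolution with a standard mollifier $\varphi_\ep$ supported in
$B_\ep$. By \eqref{C1},
\begin{equation}\label{beta}
E\int\beta(\rho^\ep_t)=E\int_0^t\!\!\int\beta''(\rho^\ep)\,J^\ep\cdot\nabla\rho^\ep .
\end{equation}
Let $\mathcal D_\ep(u)$ be the average of $|J|^2/\rho+|\nabla\sqrt{P(\rho)}|^2$ over
$u+B_\ep$. It converges almost everywhere and in $L^1$.

Only points with $\rho^\ep(u)\le k$ contribute to \eqref{beta}; consider such a point.
Cauchy--Schwarz gives $|J^\ep|^2\le C\mathcal D_\ep$. By Proposition \ref{eq}(ii),
$\rho\wedge k_2$ is a Lipschitz function of $\sqrt{P(\rho)}$, so
$|\nabla(\rho\wedge k_2)^\ep|^2\le C\mathcal D_\ep$. The remainder $m=(\rho-k_2)_+$
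satisfies, by \eqref{C2},
\[
m\le Cg^2,\qquad g:=\big(\sqrt{P(\rho)}-\sqrt{P(k_1)}\big)_+ .
\]
Since $\rho^\ep(u)\le k<k_1$, the function $g$ vanishes on a fixed positive fraction
of $u+B_\ep$. Poincar\'e's inequality gives $\fint_{u+B_\ep}m\le C\ep^2\mathcal D_\ep$,
whence $|\nabla m^\ep|\le C\ep\mathcal D_\ep$. Using $|\nabla\varphi_1|^2\le C\varphi_1$,
we also have
\[
|\nabla m^\ep|^2\le C\ep^{-2}\,m^\ep\fint_{u+B_\ep}m\le C\mathcal D_\ep .
\]
So the integrand on the right of \eqref{beta} is dominated by $C\mathcal D_\ep$. It
converges almost everywhere to $\beta''(\rho)J\cdot\nabla(\rho\wedge k_2)$, which is
nonpositive by \eqref{C3}. Hence $E\int\beta(\rho_t)=0$ for almost every $t$.
\end{proof}

Consequently $\nabla\rho$ and $J$ are square integrable, and $J=-M(\rho)\nabla\rho$
with $M=KP'$. On compact subsets of $[0,\rho_*)$ the matrix $M$ is Borel, symmetric,
bounded and uniformly positive. A solution $\bar\rho$ of \eqref{pde} exists: smooth
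$M$, use the maximum principle and the energy estimate, and pass to the limit by the
Aubin--Lions lemma, writing $M(\bar\rho)\nabla\bar\rho=\Div\int_0^{\bar\rho}M$.

We compare $\rho$ with any solution $\bar\rho$ by doubling the space variable, as in
the $L^1$ theory of \cite{CP}. Let $\phi\ge0$ be a smooth kernel. Let $\beta_\delta$
be smooth convex approximations of $|\cdot|$, with $\beta_\delta''$ of mass $2$,
supported in $[-\delta,\delta]$. Use \eqref{C1} with
\[
B(t,u,r)=\int\phi(u-u')\,\beta_\delta(r-\bar\rho_t(u'))\,du' .
\]
This is allowed after mollifying in time, since $\partial_tB$ and its derivatives in
$(u,r)$ are bounded by $C(1+\|\nabla\bar\rho_t\|_2^2)$. Let $\varphi$ tend to the
Dirac mass. Write $a=\nabla\rho(u)$, $b=\nabla\bar\rho(u')$ and $\Sigma=M^{1/2}$.
After an integration by parts, the time derivative of
$E\iint\phi\,\beta_\delta(\rho-\bar\rho)$ is
\begin{align*}
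&-E\iint\phi\,\beta_\delta''(\rho-\bar\rho)\,(a-b)\cdot\big(M(\rho)a-M(\bar\rho)b\big)\\
&\qquad=-E\iint\phi\,\beta_\delta''(\rho-\bar\rho)\,|\Sigma(\rho)a-\Sigma(\bar\rho)b|^2
+E\iint\phi\,a\cdot R_\delta(\rho,\bar\rho)b,
\end{align*}
where $R_\delta(r,s)=\beta_\delta''(r-s)\big(M(r)+M(s)-2\Sigma(r)\Sigma(s)\big)$. By
the chain rule, the last term equals
\[
E\iint\nabla_u\nabla_{u'}\phi:\int_0^{\rho(u)}\!\!\int_0^{\bar\rho(u')}R_\delta(r,s)\,ds\,dr .
\]
This tends to zero with $\delta$, because
$|R_\delta|\le C\beta_\delta''(r-s)|\Sigma(r)-\Sigma(s)|$ and translations are
continuous in $L^1$. Letting $\phi$ tend to the Dirac mass, we conclude that
$E\|\rho_t-\bar\rho_t\|_1=0$. Thus every limit point equals every solution of
\eqref{pde}, which gives both assertions of the theorem.

\subsection{Proof of \eqref{C1}}

Sample $(t,(x_i))$ according to $\EE$ and, independently, $y$ uniformly in $[0,N)^d$.
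Let $\eta$ be the periodic extension of the configuration, and put
$\theta=(t,\pi^N,y/N)$. Let $\varpi^N$ be the image of $N^{-d}\tr S/d$ under
$x\mapsto x/N$. Denote by $Q_N$ the law of $(\theta,\varpi^N,\tau_y(\omega,\eta))$.

By \eqref{ent}, these laws are tight and each $\eta(B_R)$ is uniformly integrable. We
pass to a limit $Q$, whose coordinates we call $\theta=(t,\pi,u)$, $\varpi$ and
$(\omega,\eta)$. Shifting $y$ shows that $Q$ is invariant under translations of
$(\omega,\eta)$. The $\omega$-marginal is $\PP$, and by ergodicity this remains true
for almost every ergodic component. Let $Q_\theta$ be the conditional law of
$(\omega,\eta)$ given $\theta$, and let $\<\cdot\>_\theta$ be the corresponding mean.
Let $\varrho=\lim_R\eta(B_R)/|B_R|$. For bounded continuous $\Phi$, uniform
integrability gives
\[
E_Q[\Phi(t,\pi,u,\varpi)\varrho]=E_Q\int\Phi(t,\pi,u',\varpi)\,\pi(du').
\]
Hence $\pi=\rho\,du$, with
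\begin{equation}\label{mean}
\rho(u)=E_Q[\varrho\,|\,\theta,\varpi].
\end{equation}

Let $\phi(x,\theta,\omega,\eta)$ be bounded and continuous, and vanish for
$x\notin B_R$. By \eqref{ent},
\[
\Big|E_{Q_N}\sum_{x\in\eta}\phi\,\xi_x\Big|^2\le C_R\,E_{Q_N}\sum_{x\in\eta}\phi^2 .
\]
By Prokhorov's theorem and the Riesz representation, along a further subsequence,
\begin{equation}\label{weak}
E_{Q_N}\sum_{x\in\eta}\phi\,\xi_x\longrightarrow E_Q\sum_{x\in\eta}\phi\,\xi_x
\end{equation}
for all such $\phi$, with a limit field $\xi_x(\theta,\omega,\eta)$. This field is
stationary for almost every $\theta$, again by shifting $y$, and
$E_Q\<|\xi|^2\>_\theta<\infty$. In the same way $j$ has a limit, also denoted $j$.
The points $y$ within a bounded distance of the boundary of $[0,N)^d$ contribute
nothing to these limits, by Cauchy--Schwarz and uniform integrability.

Put $J=-\<j\>_\theta$, so that $|J|^2\le\rho\<|j|^2\>_\theta$. The forward equation is
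\begin{equation}\label{FP}
\frac d{dt}\int\Psi f_t\,d\mu^N=\int\Big(\partial_t\Psi-N\sum_i\nabla_i\Psi\cdot j_i\Big)f_t\,d\mu^N .
\end{equation}
For $\Psi=\Phi(t,\pi^N)$ we have
$N\nabla_i\Psi=N^{-d}\nabla\frac{\delta\Phi}{\delta\pi}(x_i/N)$. So \eqref{C1} follows
from \eqref{weak} for $j$.

\subsection{Proof of \eqref{C2}}

(a) \emph{Local equilibrium.} Let $h\in C_c^\infty(B_R)$. Call $F(\omega,\eta)$
\emph{admissible} if it is bounded, continuous and local, and vanishes when
$\eta(B_{R+2})$ is large. Integration by parts in the position of one particle gives
\[
E_{Q_N}\sum_{x\in\eta}\big(\nabla h(x)+N^{-1}h(x)\xi_x\big)e^{W(x,\eta-x)}F(\omega,\eta-x)=0 .
\]
The term containing $\xi$ disappears in the limit. Consider the measure in
$(x,\omega,\eta)$ defined under $Q$ by the left side of \eqref{GNZ}. We have shown that
its product with $e^W$ is translation invariant in $x$. So it equals
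$e^{-W(x,\eta)}dx\,\mathcal R(d\omega,d\eta)$ for some measure $\mathcal R$, which is
finite on each set $\{\eta(B_2)\le k\}$. For admissible $F$,
\[
\int F\Big(\fint_{B_L}e^{-W(x,\eta)}dx\Big)d\mathcal R=\frac1{|B_L|}E_Q\sum_{x\in\eta\cap B_L}F(\omega,\eta-x).
\]
As $L\to\infty$, the inner average tends $Q$-almost surely to a positive limit
$\psi(\eta)$. Adding a point does not affect this limit, so it also exists
$\mathcal R$-almost everywhere. We obtain $\psi\,d\mathcal R=\varrho\,dQ$. This is
\eqref{GNZ} with the random activity $z=\varrho/\psi$ inside the expectation.

The ergodic component of $(\omega,\eta)$ is determined by spatial averages, so it too
is unaffected by adding a point. Hence almost every component is either a Gibbs state
or concentrated on $\eta=0$. By Proposition \ref{eq}(i) and the mean ergodic theorem,
\begin{equation}\label{one}
S_r(0)\longrightarrow P(\varrho)I\quad\text{in }L^1(Q)\text{ as }r\to\infty .
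\end{equation}
In particular $P(\varrho)\ge\varrho$.

(b) \emph{The pressure does not oscillate.} Put $P_r=\tr S_r/d$. Truncating the kernel
approximates $S_r(0)$ by continuous local functions in $L^1(Q_N)$, uniformly in $N$.
So by \eqref{one}, $S_r-P_rI$ tends to zero in measure as $N\to\infty$ and then
$r\to\infty$. Fix $q_1\in(1,q)$. If $V\ne0$, Proposition \ref{high} and
$\|S_r\|_q\le\|S_1\|_q$ improve this to
\begin{equation}\label{iso}
\|S_r-P_rI\|_{q_1}\longrightarrow0\quad\text{in probability.}
\end{equation}
If $V=0$, the left side is zero.

We claim that $\|P_r-P_{\ep N}\|_1\to0$ in probability as $N\to\infty$, $r\to\infty$
and $\ep\to0$, in this order. If $V\ne0$, use
\[
\Pi_r=P_r-\fint P_r+\Delta^{-1}\Div\Div(S_r-P_rI).
\]
Since $S_{\ep N}-P_{\ep N}I$ is an average of translates of $S_r-P_rI$, this gives
\[
\|P_r-P_{\ep N}\|_1\le\|\Pi_r-\Pi_{\ep N}\|_1+C\|S_r-P_rI\|_{q_1},
\]
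and we apply \eqref{Pi} and \eqref{iso}. If $V=0$ and $r\le r'\le2r$, then
$\|P_r-P_{r'}\|_1\le C(r\|\nabla P_r\|_1)^{1/2}$, because $\|P_r\|_1\le C$ and the
Poisson kernel has a moment of order $1/2$. Now apply Lemma \ref{div} and sum over
dyadic scales.

The number $P_{\ep N}(y)$ is the Poisson integral of $\varpi^N$ at $y/N$ and height
$\ep$. The limit $\varpi$ has a density, by Proposition \ref{high} if $V\ne0$, and
because $\varpi=\pi$ if $V=0$. The claim and \eqref{one} therefore give
$P(\varrho)=\varpi(u)$ almost surely. Level sets of $P$ are intervals, so \eqref{mean}
yields
\begin{equation}\label{two}
P(\varrho)=\varpi(u)=P(\rho(u))\ge\rho(u)\qquad Q\text{-almost surely.}
\end{equation}

(c) \emph{Balance of forces.} Let $X$ be a vector-valued trigonometric polynomial on
$\T^d$. Let $\Phi(t,\pi)$ be a smooth function of $t$ and of finitely many Fourier
coefficients of $\pi$. Put $Y_N=N^{-d}\int(\nabla X)(x/N):S(dx)$. By \eqref{ibp},
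\[
\EE[\Phi Y_N]=-\EE\Big[\Phi\,N^{-d}\sum_iX(x_i/N)\cdot\xi_i\Big]+O(N^{-d}).
\]
The variables $Y_N$ are uniformly integrable. Indeed, they are bounded if $V=0$.
Otherwise $|Y_N|\le CN\|\Div S_N\|_1$, and Lemma \ref{div} bounds them in $L^{4/3}$.
By \eqref{iso}, $Y_N-\int\Div X\,d\varpi^N\to0$ in probability. Passing to the limit
with \eqref{weak} and \eqref{two}, we find
\begin{equation}\label{bal}
\nabla P(\rho)=\<\xi\>_\theta .
\end{equation}
Thus $|\nabla P(\rho)|^2\le\rho\<|\xi|^2\>_\theta\le P(\rho)\<|\xi|^2\>_\theta$, which
proves \eqref{C2}.

\subsection{Proof of \eqref{C3}}

Both sides vanish where $\rho=0$. For almost every $\theta$ with $0<\rho(u)<\rho_*$,
\eqref{two} and Proposition \ref{eq} give $\varrho=\rho(u)$ and
$Q_\theta=\PP\otimes\mu_{\rho(u)}$. We verify three properties of the limit fields for
these $\theta$. In each case countably many test functions suffice.

First, $j=\A\xi$. Apply \eqref{weak} with test functions that vanish when
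$\eta(B_{R+2})$ is large. By \eqref{a}, pairing such a function with $j$ amounts to
pairing another bounded continuous function with $\xi$.

Second, $j\perp\mathcal E_\rho$. Let $F\in\mathcal C$. Let $\Phi(\theta)$ be a smooth
function of $t$, $u$ and finitely many Fourier coefficients of $\pi$, vanishing at
$t=0$ and $t=T$. Integrate \eqref{FP} in time, with
\[
\Psi=N^{-1}\fint\Phi(t,\pi^N,y/N)\,F(\tau_y(\omega,\eta))\,dy .
\]
The terms containing $\partial_t\Phi$ or $\nabla_i\Phi$ are $O(N^{-1})$. Hence
$E_Q[\Phi\sum_x\nabla_xF\cdot j_x]=0$, and we use \eqref{DF}.

Third, $\xi$ is closed. Let $h\in C_c^\infty(B_R^m)$, let $F$ be admissible, and let
$k,l$ be two coordinates of $\R^{md}$. For $m$ distinct particles
$\mathbf x=(x_1,\dots,x_m)$, let $\eta'$ be the remaining configuration and put
$W'=H(\mathbf x)+\sum_iW(x_i,\eta')$. With $\eta'$ fixed,
\[
\int(\partial_kf_t\,\partial_lh-\partial_lf_t\,\partial_kh)\,d\mathbf x=0 .
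\]
Removing $m$ particles changes $\Phi(\theta)$ by $O(N^{-d})$. Consequently
\[
E_{Q_N}\Big[\Phi(\theta)\sum_{\mathbf x}(\xi^k\partial_lh-\xi^l\partial_kh)\,e^{W'}F(\omega,\eta')\Big]=O(N^{-d}),
\]
where $\xi^k$ is the $k$th coordinate of $(\xi_{x_1},\dots,\xi_{x_m})$. Pass to the
limit by \eqref{weak} and apply \eqref{GNZ} $m$ times. The factor $e^{W'}$ cancels,
and what remains is the definition of a closed field.

Theorem \ref{T2} now gives $\xi\in e+\mathcal E_\rho$ for some $e\in\R^d$. Constants
are orthogonal to $\mathcal E_\rho$, so \eqref{bal} gives $\rho e=\nabla P(\rho)$.
Since $\A\xi\perp\mathcal E_\rho$, the field $\xi$ is the minimizer for \eqref{K}, and
polarization gives $\<\A\xi\>=\rho K(\rho)e$. This is \eqref{C3}.\qed

\section{Proof of Theorem \ref{T2}}

We work under $Q=\PP\otimes\mu_\rho$. Let $\xi$ be closed and put
$h(x)=\xi_x(\omega,\eta+x)$. This is a stationary ergodic random field on $\R^d$, and
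$zE[|h(0)|^2e^{-W(0,\eta)}]=\<|\xi|^2\>$. By Poisson domination, $e^{W(0,\eta)}$ has
all moments. So $h(0)\in L^\lambda$ for every $\lambda<2$. Subtracting a constant from
$\xi$, we may assume that $Eh(0)=0$. It then suffices to prove that
$\<\xi\cdot j\>=0$ for every $j\perp\mathcal E_\rho$.

(a) \emph{The potential of $\xi$ is small.} Let $\Lambda$ be the open ball of radius
$3\ell$, and put $L=\ell^{1+d/2}$ and
$\mathcal G=\sigma(\omega,\eta_{\Lambda^c},\eta(\Lambda))$. Given the exterior,
$\Lambda$ is empty with positive probability. So the law of
$(\omega,\eta_{\Lambda^c})$ is absolutely continuous with respect to $Q$. Hence, given
$\mathcal G$, the field $(\xi_x)_{x\in\eta_\Lambda}$ is the gradient of a symmetric
function $G_0\in H^1(\Lambda^m)$, where $m=\eta(\Lambda)$. Normalize $G_0$ to have
conditional median zero, and let $G=(G_0\wedge L)\vee(-L)$. We claim that
\begin{equation}\label{sub}
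EG^2=o(L^2)\qquad\text{as }\ell\to\infty .
\end{equation}

Fix $\rho'\in(\rho,\rho_*)$. With probability tending to one,
$m\le\rho'|B_{3\ell-1}|$. The exterior points do not reach $B_{3\ell-1}$. On this
event, the two inequalities used for \eqref{zrho} show that Lemma \ref{gap}(a) applies
with $Z=\alpha(\rho')|B_{3\ell-1}|$, and then
$m\kappa/Z\le\kappa\rho'/\alpha(\rho')<1$. The choice of the median gives
$E[G^2|\mathcal G]\le2\Var(G|\mathcal G)$.

Put $u(x)=G_0(\eta+x)$ and $\bar u=\fint_\Lambda u$, so that $\nabla u=h$. Bound each
one-particle variance by comparison with the truncation of $\bar u$, and use
\eqref{GNZ}. We obtain
\begin{equation}\label{sub2}
EG^2\le o(L^2)+CE\int_\Lambda\min\{|u-\bar u|^2,4L^2\}\,dx .
\end{equation}
Let $X_\ell=\ell^{-2}\fint_\Lambda|u-\bar u|^2$, and fix
$\lambda\in(1,2)$ with $\lambda>2d/(d+2)$. By the ergodic theorem
\cite[Chapter 7]{JKO}, $h(\ell\,\cdot)\to0$ weakly in $L^\lambda(B_3)$, almost surely.
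Rellich's theorem gives $X_\ell\to0$. With $\lambda'=\lambda/(2-\lambda)$, the Sobolev
and H\"older inequalities give
\[
X_\ell\le C\Big(\fint_\Lambda|h|^2e^{-W}\Big)\Big(\fint_\Lambda e^{\lambda'W}\Big)^{1/\lambda'} .
\]
The first average is uniformly integrable. The second exceeds a suitable constant
with probability $O(\ell^{-2d})$, by Poisson domination and a fourth moment bound for
finitely dependent sums. So the last term of \eqref{sub2} is at most
$o(\ell^{d+2})+C\ell^dL^2\ell^{-2d}$, and \eqref{sub} follows.

(b) \emph{Localization.} We adapt the spatial martingale of \cite{JLQY,GGM}. Let
$\F_s=\sigma(\omega,\eta_{B_s})$. We claim that
\begin{equation}\label{loc}
\Big|\frac1\ell\int_\ell^{2\ell}E\sum_{x\in\eta\cap B_s}j_x\cdot E[\nabla_xG|\F_s]\,ds\Big|
\le C\ell^{d/2-1}(EG^2)^{1/2}.
\end{equation}
Multiply $G$ by $1\{\eta(B_{3\ell+1})\le k\}$, then dilate and mollify it on each
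convex set $\Lambda^m$. Both sides are continuous under these approximations. So in
proving \eqref{loc} we may assume that $G$ is $C^1$ in the points of $\Lambda$, with
bounded gradient.

Let $M_s=E[G|\F_s]$. By \eqref{GNZ}, given $\F_s$ the exterior configuration $\zeta$
has law proportional to
\begin{equation}\label{ext}
\exp\Big(-\sum_{x\in\eta\cap B_s}W(x,\zeta)\Big)\,1\{\zeta(B_s)=0\}\,\mu_\rho(d\zeta).
\end{equation}
So $M_s$ is continuous in $s$, except for jumps $\Delta M_{|x|}$ at the radii of the
points. For $|x|<s$,
\[
\nabla_xM_s=E[\nabla_xG|\F_s]-c_{x,s},\qquad c_{x,s}=\Cov\big(M_{s+1},\nabla_xW(x,\zeta)\,\big|\,\F_s\big).
\]
The function $F=\ell^{-1}\int_\ell^{2\ell}M_s\,ds$ is bounded, local and uniformly
Lipschitz in each point. Almost everywhere,
\begin{equation}\label{gradF}
\nabla_xF=\frac1\ell\int_\ell^{2\ell}1_{\{|x|<s\}}\big(E[\nabla_xG|\F_s]-c_{x,s}\big)ds
-\frac{1_{\{\ell<|x|<2\ell\}}}\ell\,\frac x{|x|}\,\Delta M_{|x|}.
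\end{equation}
Mollifying the positions and approximating in $\omega$ produces functions of
$\mathcal C$ whose gradients converge to that of $F$ in mean square. Hence
$E\sum_x\nabla_xF\cdot j_x=0$, by \eqref{DF}.

To estimate the covariances, take $\F_s$-measurable vectors $(e_x)$ and put
$g(y)=\sum_{x\in\eta\cap B_s}e_x\cdot\nabla V(x-y)$. Since $V\ge0$ has bounded second
derivatives, $|\nabla V|^2\le CV$. Therefore
\[
g(y)^2\le C\,W(y,\eta_{B_s})\sum_x|e_x|^2\,1_{\{|x-y|\le1\}}.
\]
The law \eqref{ext} is tail trivial, being absolutely continuous with respect to
$\mu_\rho$. Apply Lemma \ref{gap}(b) in $B_R\setminus B_s$ and let $R\to\infty$. Since
$We^{-W}\le1$, this gives
\[
\Var\Big(\sum_{y\in\zeta}g(y)\,\Big|\,\F_s\Big)\le C\int g(y)^2e^{-W(y,\eta_{B_s})}dy\le C\sum_x|e_x|^2 .
\]
By duality, $\sum_x|c_{x,s}|^2\le C\Var(M_{s+1}|\F_s)$. Moreover $c_{x,s}=0$ if
$s>|x|+1$. Orthogonality of martingale increments gives
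\[
\int_0^\infty E|M_{s+1}-M_s|^2ds\le EG^2,\qquad E\sum_x|\Delta M_{|x|}|^2\le EG^2 .
\]
So the covariance and jump terms in \eqref{gradF} have expected sum of squares at most
$C\ell^{-2}EG^2$. As $E\sum_{x\in\eta\cap B_{2\ell}}|j_x|^2\le C\ell^d$,
Cauchy--Schwarz proves \eqref{loc}.

(c) \emph{Conclusion.} By \eqref{sub}, the right side of \eqref{loc} is $o(\ell^d)$.
On the left, $\nabla_xG=\xi_x1\{|G_0|<L\}$. The indicator tends to $1$ in probability
by \eqref{sub}, and $\ell^{-d}\sum_{x\in\eta_\Lambda}|\xi_x|^2$ is uniformly
integrable. Approximating $j$ by local fields shows that
\[
E\sum_{x\in\eta\cap B_s}\big|j_x-E[j_x|\F_s]\big|^2=o(\ell^d),\qquad\ell\le s\le2\ell,
\]
uniformly in $s$. The left side of \eqref{loc} is therefore
\[
|\<\xi\cdot j\>|\,\frac1\ell\int_\ell^{2\ell}|B_s|\,ds+o(\ell^d).
\]
Hence $\<\xi\cdot j\>=0$.\qed

\end{document}
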